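# The two-dimensional Ising–Kac model with Kawasaki dynamics converges to the stochastic Cahn–Hilliard equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the near-critical Ising–Kac model on the two-dimensional torus, evolving by nearest-neighbour spin exchanges, converges to the Wick-renormalised conservative stochastic Cahn–Hilliard equation. This is the two-dimensional case of a conjecture of Giacomin, Lebowitz and Presutti. The result holds throughout the critical window, for deterministic initial data far from equilibrium, and for a class of rates that includes Metropolis and heat bath.

## 1. Introduction

### 1.1 Previous results

Giacomin, Lebowitz and Presutti [GLP] conjectured that the critical fluctuations of the Ising–Kac model solve the stochastic Allen–Cahn equation under Glauber dynamics, and the stochastic Cahn–Hilliard equation under Kawasaki dynamics.

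The Glauber case was proved in dimension one in [BPRS, FR], in dimension two by Mourrat and Weber [MW], and in dimension three by Grazieschi, Matetski and Weber [GMW]. Hairer and Iberti [HI] proved convergence of the two-dimensional Gibbs measures.

For Kawasaki dynamics, all the results I know are one-dimensional, where no renormalisation is needed.

- Iberti [I] proved convergence conditionally on an unproved estimate.
- Wu [W] treated a regularised SPDE in place of the particle system.
- A preprint of Zhang [Z] obtains convergence of the particle system on the high-temperature side of the critical window.

Röckner, Yang and Zhu [RYZ] solved the two-dimensional limit equation, and named its derivation from Kawasaki dynamics as a motivation for their work. We give that derivation.

### 1.2 The result

Let $N\in\mathbb N$, $\gamma=N^{-1/2}$, $\Lambda=(\mathbb Z/N\mathbb Z)^2$ and $\mathbb T^2=\mathbb R^2/\mathbb Z^2$. Fix a radial function $K\in C_c^\infty(\mathbb R^2)$ with $K\ge0$ and $\int K=1$, and put $D=\frac14\int|x|^2K$. Let $\kappa(x)=z_\gamma\gamma^2K(\gamma x)$, periodised, with $z_\gamma$ chosen so that $\sum_\Lambda\kappa=1$. For $\sigma\in\{\pm1\}^\Lambda$ set
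$$h_x=\sum_{y\in\Lambda}\kappa(x-y)\sigma_y\quad(x\in\mathbb R^2),\qquad H(\sigma)=-\tfrac12\sum_{x\in\Lambda}\sigma_xh_x,\qquad \nu\propto e^{-\beta H}.$$

Write $\sigma^{yz}$ for $\sigma$ with the spins at $y$ and $z$ exchanged. The Kawasaki dynamics exchanges the spins across each nearest-neighbour bond $b$ at rate
$$c_b(\sigma)=\Phi\big(\beta(H(\sigma^b)-H(\sigma))\big).$$
Here $\Phi>0$ is locally Lipschitz, $\Phi(0)=1$ and $\Phi(-u)=e^u\Phi(u)$. Thus $\nu$ is reversible. The rescaled field is
$$X_\gamma(t,x)=\gamma^{-1}h_{Nx}(N^3t),\qquad x\in\mathbb T^2 .$$

For an arbitrary $A\in\mathbb R$ we take
$$\beta=1+\gamma^2\big(\mathfrak c_\gamma+K(0)+A+o(1)\big),\qquad 
\mathfrak c_\gamma=\gamma^2\!\!\sum_{k\in2\pi\mathbb Z^2\setminus0}\frac{\hat K(\gamma k)^2}{1-\hat K(\gamma k)}=\frac{\log\gamma^{-1}}{2\pi D}+O(1). \tag{1.1}$$
The term $K(0)$ compensates for the self-interaction in $H$. The limit equation is
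$$\partial_tX=\Delta\Big(-D\Delta X+\tfrac13:\!X^3\!:-AX\Big)+\sqrt2\,\operatorname{div}\xi,\tag{1.2}$$
where $\xi$ is an $\mathbb R^2$-valued space-time white noise. For $A=0$ it is the equation of [RYZ], up to constants. Its solution is defined in Section 3.

Let $\mathcal C^a$ be the closure of the smooth functions in $B^a_{\infty,\infty}(\mathbb T^2)$. Let $p_s$ be the kernel of the lattice heat semigroup $e^{s\Delta}$ on $\Lambda$.

**Theorem 1.** *There is an absolute constant $\alpha_0>0$ with the following property. Let $0<\alpha<\alpha_0$ and $X_0\in\mathcal C^{-\alpha}$. Assume (1.1), and suppose that the deterministic initial configurations satisfy*
$$\|X_\gamma(0)-X_0\|_{\mathcal C^{-\alpha}}\to0,\qquad \|p_N*\sigma(0)\|_\infty\le\gamma^{1-2\alpha}.\tag{1.3}$$
*Then for every $T>0$ the process $X_\gamma$ can be coupled with the solution $X$ of (1.2) started at $X_0$ so that*
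$$\sup_{t\le T}\|X_\gamma(t)-X(t)\|_{\mathcal C^{-4\alpha}}\longrightarrow0\quad\text{in probability as }N\to\infty.$$

The second condition in (1.3) excludes large oscillations at the Kac scale that $\kappa$ might not detect. Section 9 shows that every $X_0\in\mathcal C^{-\alpha}$ occurs, and treats a quench from infinite temperature and the equilibrium dynamics. We do not treat dimension three or infinite volume.

### 1.3 Method

Under Glauber dynamics the drift of $h$ is essentially a function of $h$. The Kawasaki current instead contains the non-gradient term $\sigma_x\sigma_{x+e}\nabla h$. This term has size $\gamma^2$ and must be identified up to $o(\gamma^5)$. The proof has three main steps.

1. After a negligible time, the entropy relative to $\nu$ has fallen from order $\gamma^{-4}$ to about $\gamma^{-2}$ (Section 4).
2. The current equals the expected gradient, plus a small error, plus currents of long-range exchanges with small coefficients. The entropy bound makes the last terms negligible (Sections 5 and 6).
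3. The microscopic noise is coupled to a Gaussian noise with a polynomially small uniform error. Only Gaussian Wick powers are then needed (Section 7).

The splitting of the limit equation is that of Da Prato and Debussche [DD], and the stopping-time scheme follows [MW]. Section 5 uses the classical entropy and Feynman–Kac method [KL]. In Section 6 an already averaged factor pays for a longer exchange, an idea from the second-order Boltzmann–Gibbs principle of Gonçalves and Jara [GJ].

## 2. Conventions and linear estimates

Microscopic time is $s$, and macroscopic time is $t=s/N^3$. On $\Lambda$, the product $\langle\cdot,\cdot\rangle$ and the norms $\|\cdot\|_p$ use unnormalised sums, $\nabla$ is the forward difference, $\operatorname{div}=-\nabla^*$ and $\Delta=\operatorname{div}\nabla$. A function $\phi$ on bonds is a pair of functions on $\Lambda$, and we put
$$|||\phi|||=\|\phi\|_1+N\|\nabla\phi\|_1 .$$

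Constants in $\lesssim$ do not depend on $N$. We write $a\prec b$, or $a=O_\prec(b)$, if $|a|\lesssim\gamma^{-C\alpha}b$ for an absolute constant $C$. Only finitely many such $C$ occur, and we choose $\alpha_0$ so that $C\alpha_0<1/100$ for all of them. The notation $O(\gamma^\infty)$ means $O(\gamma^n)$ for every $n$.

We have $\|\nabla^n\kappa\|_p\lesssim\gamma^{n+2-2/p}$. Since $\kappa$ is even, also $|\nabla\kappa(r)|\lesssim\gamma^4(1+|r|)$.

Every configuration satisfies $\|X_\gamma\|_{C^n}\lesssim_n\gamma^{-1-n}$. So frequencies above $\gamma^{-1-\alpha/2}$ contribute $O(\gamma^\infty)$ to $X_\gamma$ and to its powers. Aliasing errors between $\Lambda$ and $\mathbb T^2$ are therefore $O(\gamma^\infty)$, and Bernstein's inequality gives
$$\|X_\gamma\|_\infty+\gamma\|\nabla X_\gamma\|_\infty\lesssim\gamma^{-2\alpha}(1+\|X_\gamma\|_{\mathcal C^{-\alpha}}),\qquad \gamma\|\nabla X_\gamma\|_\infty\lesssim\gamma^{-\alpha}(1+\|X_\gamma\|_\infty).\tag{2.1}$$

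**Martingales.** Put $j_b=c_b\nabla_b\sigma$. Then
$$d\sigma=\operatorname{div}j\,ds+\operatorname{div}dM.\tag{2.2}$$
The martingales $M_b$ have jumps $\pm2$, no common jumps, and brackets $\int c_b(\nabla_b\sigma)^2ds$. Moreover $|c_b-1|\lesssim|\nabla_bh|+\gamma^4\lesssim\gamma$.

Freedman's inequality says that a martingale $\mathcal M$ starting at zero, with jumps bounded by $a$, satisfies
$$\mathbb P(|\mathcal M|>u,\ \langle\mathcal M\rangle\le v)\le2e^{-u^2/(2v+2au)}.$$
For deterministic $\phi_s$ it gives, with probability $1-O(N^{-1000})$,
$$\Big|\int\langle\phi_s,dM\rangle\Big|\lesssim\log N\Big[\Big(\int\|\phi_s\|_2^2ds\Big)^{1/2}+\sup_s\|\phi_s\|_\infty\Big].\tag{2.3}$$

**The grid.** We apply such estimates simultaneously on a grid of mesh $N^{-100}$ in microscopic space and time. It has $O(N^{305})$ points. With probability $1-O(N^{-10})$ there are at most $N^6$ jumps in total, and at most one between consecutive grid times. We work on this event. It lets us extend the bounds below from grid points to all points.

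**The linear semigroup.** Let $P_s$ be the kernel of $\exp(s\Delta(1-\kappa*))$. Let $\mathcal B=2\pi\mathbb Z^2\cap(-\pi N,\pi N)^2$. The symbol of $P_{N^3t}$ is $e^{-t\lambda(k)}$, where
$$\lambda=N\omega(1-\hat\kappa),\qquad\omega(k)=4N^2\sum_{i=1}^2\sin^2\frac{k_i}{2N},\qquad\hat\kappa(k)=\sum_x\kappa(x)e^{-ik\cdot x/N}.$$
By Poisson summation, $\hat\kappa(k)=\hat K(\gamma k)+O(\gamma^\infty)$ on $[-\pi N,\pi N]^2$, together with derivatives. On this square, therefore,
$$\lambda(k)\asymp|k|^2\min(|k|^2,\gamma^{-2}),\qquad|\lambda(k)-D|k|^4|\lesssim\gamma^2|k|^6,\qquad|\partial^n\lambda|\lesssim\lambda|k|^{-n}\quad(n\le2).\tag{2.4}$$

On $\mathbb T^2$ let $S_t=e^{-tD\Delta^2}$, and let $S_t^\gamma$ be convolution with $\sum_yP_{N^3t}(y)\delta_{y/N}$. For $x\in\mathbb T^2$ put
$$\psi^x_s=P_s*\kappa(Nx-\cdot),\qquad\phi^x_s=\nabla\psi_s^x.$$

**Lemma 2.** *Uniformly in $x$, $s\ge0$ and $0<t\le T$:*

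*(i) $\|P_s\|_1\lesssim1$, and hence $\|\phi^x_s\|_\infty\lesssim\gamma^3$.*

*(ii) $\int_0^\infty\|\phi^x_s\|_2^2ds\lesssim\gamma^2\log N$ and $\int_0^\infty\|\nabla\phi^x_s\|_2^2ds\lesssim\gamma^4$.*

*(iii) $\|\phi^x_s\|_1+(1+s)\|\partial_s\phi^x_s\|_1\lesssim1$ and $|||\phi^x_{N^3t}|||\lesssim N^{-1}t^{-3/4}$.*

*(iv) In $\ell^2(2\pi\mathbb Z^2)$,*
$$\big\|1_{\mathcal B}(e^{-t\lambda}-e^{-tD|k|^4})\big\|\lesssim\gamma^2t^{-3/4},$$
$$\big\|1_{\mathcal B}\,\omega\hat K(\gamma k)e^{-t\lambda}-|k|^2e^{-tD|k|^4}\big\|\lesssim\min(t^{-3/4},\gamma^2t^{-5/4}).$$

*Proof.* (i) For $s\le N$ use $P_s=p_s*\exp(-s\Delta\kappa*)$ and $\|\Delta\kappa\|_1\lesssim N^{-1}$. For $t\ge\gamma^4$, work on $\mathbb Z^2$ and periodise afterwards. By (2.4),
$$\min(t|k|^4,t^{1/2}|k|^2)\lesssim t\lambda\lesssim t|k|^4.$$
So $e^{-t\lambda}$ and its second derivatives have $L^2(dk)$ norms $O(t^{-1/4})$ and $O(t^{1/4})$. Apply Cauchy–Schwarz with the weight $1+|y|^2/(Nt^{1/4})^2$, and then Parseval.

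(ii) The discrete Fourier transform of $\kappa(Nx-\cdot)$ is $O((1+\gamma|k|)^{-10})$. Use Parseval and (2.4), and integrate in time.

(iii) Use $\|\cdot\|_1\le N\|\cdot\|_2$. The first bound follows from $N\|\nabla\kappa\|_2\lesssim1$ and the spectral theorem. For the second, Parseval gives $N\|\nabla^n\psi^x_{N^3t}\|_2\lesssim N^{-n}t^{-(n+1)/4}$ for $n=1,2$.

(iv) For $|k|\le\gamma^{-1}$ the two differences are $O(\gamma^2|k|^2e^{-ct|k|^4})$ and $O(\gamma^2|k|^4e^{-ct|k|^4})$. For larger $k$, bound each term separately, using that both exponents are at least $ct\gamma^{-2}|k|^2$. Then sum over $k$. ∎

## 3. The limit equation

Let $w_k$, $k\in2\pi\mathbb Z^2\setminus0$, be two-sided standard complex Brownian motions, independent except that $w_{-k}=\bar w_k$. Define the stationary fields
$$Z(t,x)=\sum_{k\neq0}\sqrt2\,|k|\,e^{ik\cdot x}\int_{-\infty}^te^{-(t-t')D|k|^4}dw_k(t'),$$
$$Z_\gamma(t,x)=\sum_{k\in\mathcal B\setminus0}\sqrt{2\omega(k)}\,\hat K(\gamma k)\,e^{ik\cdot x}\int_{-\infty}^te^{-(t-t')\lambda(k)}dw_k(t').$$
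Then $\partial_tZ=-D\Delta^2Z+\sqrt2\operatorname{div}\xi$ for a white noise $\xi$. Also $\mathfrak c'_\gamma:=\mathbb EZ_\gamma^2=\mathfrak c_\gamma+o(1)$.

**Lemma 3.** *For every $a>0$, $Z_\gamma\to Z$ in $C([0,T];\mathcal C^{-a})$, and*
$$Z_\gamma^2-\mathfrak c_\gamma'\to\ :\!Z^2\!:,\qquad Z_\gamma^3-3\mathfrak c'_\gamma Z_\gamma\to\ :\!Z^3\!:\qquad\text{in }L^8([0,T];\mathcal C^{-a}),$$
*all in probability. Moreover $\sup_{t\le T}\|Z_\gamma(t)\|_\infty\le\log^2N$ with probability tending to one.*

*Proof.* At a fixed time, let $f_\gamma$, $f$ and $\tilde f_\gamma$ be the spectral densities of $Z_\gamma$ and $Z$ and their cross density. All are $O(|k|^{-2})$, and $f_\gamma,\tilde f_\gamma\to f$ pointwise.

The difference of the $n$-th Wick powers has spectral density $n!(f_\gamma^{*n}-2\tilde f_\gamma^{*n}+f^{*n})$. This tends to zero pointwise and is $O((1+|k|)^{-2+a})$ for every $a>0$. Hypercontractivity and Besov embedding give convergence in every $L^p(\Omega;\mathcal C^{-a})$. By stationarity we may integrate this in time.

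The increments of the $k$-th mode have variance $O(|k|^{-2}\min(1,|k|^4|t-t'|))$, so Kolmogorov's criterion gives uniformity in time for $n=1$. The last claim follows from $\mathfrak c_\gamma'\lesssim\log N$, Gaussian tails on the grid, and the same increment bound. ∎

Fix $\varepsilon=1/100$ and $0<a\le\varepsilon$. For data $u\in\mathcal C^{-a}$, $A\in\mathbb R$ and $Z_1,Z_2,Z_3\in L^8([0,T];\mathcal C^{-\varepsilon})$, consider
$$Y(t)=S_tu+\int_0^t\Delta S_{t-t'}\Big[\tfrac13Y^3+Y^2Z_1+YZ_2+\tfrac13Z_3-A(Y+Z_1)\Big]dt'.\tag{3.1}$$
We use the norm $\sup_t\big(\|Y(t)\|_{\mathcal C^{-a}}+t^\varepsilon\|Y(t)\|_{\mathcal C^{2\varepsilon}}\big)$.

**Lemma 4.** *Equation (3.1) has a unique maximal solution, which continues as long as it is bounded in $\mathcal C^{-a}$. The set of data for which it exists on $[0,T]$ is open. On this set $Y$ depends continuously on the data, and the integral term is locally bounded in $L^\infty([0,T]\times\mathbb T^2)$.*

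*Proof.* Multiplication is continuous from $\mathcal C^{2\varepsilon}\times\mathcal C^{-\varepsilon}$ to $\mathcal C^{-\varepsilon}$. So the $\mathcal C^{-\varepsilon}$ norm of the bracket is at most $(t')^{-3\varepsilon}$ times an $L^8$ function of time, with a corresponding Lipschitz bound. Also
$$\|\Delta S_t\|_{\mathcal C^{-\varepsilon}\to\mathcal C^{2\varepsilon}}\lesssim t^{-(2+3\varepsilon)/4},\qquad \tfrac{2+3\varepsilon}4+3\varepsilon+\tfrac18<1.$$
By Hölder's inequality the integral is bounded in $\mathcal C^{2\varepsilon}$, with a positive power of $t$ to spare. The map is thus a contraction on a time interval depending only on the size of the data. Iterating gives the claims. ∎

The solution of (1.2) is $X=Z+Y$, where $Y$ solves (3.1) with $u=X_0-Z(0)$ and $Z_n=\ :\!Z^n\!:$.

Let $\Pi_n$ be a smooth Fourier cutoff and $c_n=\mathbb E(\Pi_nZ)^2$. The same estimates show that, up to its explosion time $T^*$, $X$ is the limit of the solutions $X^n$ with nonlinearity
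$$G^n=\Pi_n\big(\tfrac13(\Pi_nX^n)^3-(c_n+A)\Pi_nX^n\big).$$
In particular $X$ is adapted to $\xi$ and is Markov. The global solutions of [RYZ] are constructed in an $H^{-1}$ energy class. We need the stronger norm above, for all $A$ and all masses.

**Proposition 5.** *For every $X_0\in\mathcal C^{-a}$, $T^*=\infty$ almost surely.*

*Proof.* Let $m=\int X_0$, and let $\mu_m$ be the law of $m+Z(0)$.

We first use Bourgain's invariant measure argument, as in [DD]. The process $X^n$ has an invariant Gibbs measure $\varrho_n\mu_m$. By Nelson's estimate [S, Ch. V], $\varrho_n$ converges in $L^2(\mu_m)$ to a positive limit. In stationarity, Cauchy–Schwarz then bounds all moments of $\|G^n(t)\|_{\mathcal C^{-\varepsilon}}$ uniformly in $n$. Hence
$$\sup_n\mathbb E\sup_{t\le T}\Big\|\int_0^t\Delta S_{t-t'}G^n\,dt'\Big\|_{\mathcal C^{2\varepsilon}}<\infty.$$
Fatou's lemma excludes explosion for $\mu_m$-almost every initial condition.

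Next we use the time-shifted Girsanov method of [MS]. Fix $X_0$ and $t>0$. The bracket $G$ in (3.1) is adapted and belongs to $L^5_{\rm loc}([0,T^*);\mathcal C^{-\varepsilon})$. Let $G_R$ equal $G$ until $T^*$ or until $\int\|G\|^5$ reaches $R$, and zero afterwards. Then
$$\int_0^t\Delta S_{t-t'}G_R(t')dt'=\int_{t/2}^tS_{t-r}\operatorname{div}v(r)\,dr,\qquad v(r)=2\nabla S_{t-r}G_R(2r-t).$$
The process $v$ is adapted, and
$$\|v(r)\|_{L^2}\lesssim(t-r)^{-(1+2\varepsilon)/4}\|G_R(2r-t)\|_{\mathcal C^{-\varepsilon}}.$$
By Hölder's inequality $\int\|v\|_{L^2}^2dr\le C_R$. Apply Girsanov's theorem and let $R\to\infty$. The law of $X(t)$ on $\{T^*>t\}$ is then absolutely continuous with respect to the law of the linear solution. That Gaussian law is equivalent to $\mu_m$ by Kakutani's theorem.

The Markov property now gives $\mathbb P(t<T^*<\infty)=0$. Let $t\downarrow0$. ∎

## 4. A priori bounds and entropy

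Let $\tau$ be the first microscopic time at which $\|X_\gamma\|_\infty>\gamma^{-3\alpha}$. Let $\mathcal G$ be the set of configurations such that
$$|\langle\sigma,f\rangle|\le\gamma^{-6\alpha}\big(\gamma\|f\|_1+\|\nabla f\|_1\big)\quad\text{for all }f:\Lambda\to\mathbb R.\tag{4.1}$$
Let $\mathcal G'$ be defined in the same way with twice the constant. Since $|f_y-f_z|\le\|\nabla f\|_1$, every $\sigma\in\mathcal G$ has $\sigma^{yz}\in\mathcal G'$ for all $y,z$. On $\mathcal G'$,
$$\|\nabla^nh\|_\infty\prec\gamma^{n+1}.\tag{4.2}$$

**Lemma 6.** *With probability $1-O(N^{-10})$:*

*(a) For $t\le2N^{-2}$, $\|X_\gamma(t)\|_\infty\lesssim\gamma^{-2\alpha}$ and $\|X_\gamma(t)-X_\gamma(0)\|_{\mathcal C^{-3\alpha}}\lesssim\gamma^\alpha$. In particular $\tau>2N$.*

*(b) $\sigma(s)\in\mathcal G$ for $N\le s\le\tau\wedge(2N+N^3T)$.*

*Proof.* Write $j=\nabla\sigma+r$, so that $\|r\|_\infty\lesssim\|\nabla h\|_\infty+\gamma^4$. For $0\le u\le s$, (2.2) gives
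$$\sigma(s)=p_u*\sigma(s-u)+\int_{s-u}^sp_{s-s'}*\operatorname{div}r\,ds'+\operatorname{div}\int_{s-u}^sp_{s-s'}*dM.\tag{4.3}$$

(a) Let $U=\|h\|_\infty+\gamma^{-1}\|\nabla h\|_\infty$, with suprema over $\mathbb R^2$. By (2.1), $U(0)\lesssim\gamma^{1-2\alpha}$. Take $u=s$ in (4.3) and convolve with $\kappa$ and $\nabla\kappa$. Using (2.3) and $\int_0^\infty\|\nabla p_s*f\|_2^2ds\le\|f\|_2^2$, we get
$$U(s)\le U(0)+C\gamma^2\int_0^s(U+\gamma^3)\,ds'+C\gamma\log N.$$
Gronwall's inequality gives $U\lesssim\gamma^{1-2\alpha}$ on $[0,2N]$.

Next, $h(s)-h(0)=\operatorname{div}v$ with $v=\int_0^s(\nabla h+\kappa*r)\,ds'+\kappa*M(s)$. For $s\le 2N$, the bound on $U$ and (2.3) give $\|v\|_\infty\lesssim\gamma^{-2\alpha}$. Hence $\|X_\gamma(t)-X_\gamma(0)\|_{\mathcal C^{-1}}\lesssim\gamma^{1-2\alpha}$. Interpolate with the uniform bound.

(b) Before $\tau$, (2.1) gives $\|r\|_\infty\lesssim\gamma^{2-4\alpha}$. Take $u=\min(s,N\gamma^{-\alpha})$ in (4.3). We use $\|\nabla p_s\|_1+\|p_s\|_2\lesssim(1+s)^{-1/2}$ for $s\le N^2$.

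The second term of (4.3) is $O(\gamma^{1-5\alpha})$. By (2.3), the third is the divergence of a field of size $O(\log^2N)$.

If $u=s\ge N$, the first term is at most $\gamma^{1-2\alpha}$ by (1.3). Otherwise write
$$p_u*\sigma=\sum_{i<n}(\delta_0-\kappa)^{*i}*p_u*h+\big((\delta_0-\kappa)*p_{u/n}\big)^{*n}*\sigma .$$
Here $\|(\delta_0-\kappa)*p_{u/n}\|_1\lesssim_n\gamma^{\alpha/2}$. For a large fixed $n$, the first term of (4.3) is therefore $O(\gamma^{1-3\alpha})$. Summation by parts gives (4.1). ∎

**Lemma 7.** *The law $\mu_s$ of $\sigma(s)$ satisfies $\operatorname{Ent}(\mu_{2N}|\nu)\prec\gamma^{-2}$.*

*Proof.* Let $\pi$ be the uniform measure and $f=d\mu_s/d\pi$. Put
$$E(s)=\pi(f\log f),\qquad I(s)=\sum_b\pi\big((\sqrt{f(\sigma^b)}-\sqrt{f(\sigma)})^2\big).$$
Use $a\log(a'/a)\le2\sqrt a(\sqrt{a'}-\sqrt a)$, Young's inequality, Lemma 6 and (4.2). For $N\le s\le2N$ they give
$$E'\le-\tfrac12I+2\sum_b\mu_s\big((c_b-1)^2\big)\le-\tfrac12I+O_\prec(1).$$

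Partition $\Lambda$ into rectangles $B$ with sides between $L_0$ and $3L_0$, where $L_0=\gamma^{-1+\alpha}$. Let $m_B$ be the mean spin in $B$. Given all the $m_B$, the measure $\pi$ is a product of uniform measures with fixed particle numbers.

Random transpositions of $n$ objects have log-Sobolev constant $O(n\log n)$ [DS]. Write each transposition in $B$ as a path of length $O(L_0)$, with each bond used by $O(L_0^3)$ paths. This gives the constant $O(L_0^2\log L_0)$ for rate-one nearest-neighbour exchanges in $B$, and the inequality tensorises.

For the block means, the binomial bound gives $\pi(m_B=m)\ge(|B|+1)^{-1}e^{-|B|m^2}$ for each attainable $m$. On $\mathcal G$ we have $m_B\prec L_0^{-1}$. The chain rule for entropy yields
$$E\le CL_0^2(\log N)I+\sum_B\mu_s\big(|B|m_B^2+\log(|B|+1)\big)\le CL_0^2(\log N)I+O_\prec(\gamma^{-2}).$$
Since $E(N)\le N^2$ and $N/L_0^2=\gamma^{-2\alpha}$, Gronwall's inequality gives $E(2N)\prec\gamma^{-2}$.

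Now
$$\operatorname{Ent}(\mu_{2N}|\nu)=E(2N)+\beta\mu_{2N}(H)+\log\pi(e^{-\beta H}).$$
On $\mathcal G$, (4.1) and (4.2) give $H\prec N^2\gamma^2=\gamma^{-2}$.

For the last term let $\kappa_+$ have symbol $\max(\hat\kappa,0)$, and put $\beta'=1-\gamma^2$. Let $g$ be a centred Gaussian field on $\Lambda$ with covariance $\beta'\kappa_+$. Since $\cosh u\le e^{u^2/2}$,
$$\pi(e^{-\beta H})\le e^{(\beta-\beta')N^2/2}\,\mathbb E\prod_x\cosh g_x\le e^{(\beta-\beta')N^2/2}\prod_k(1-\beta'\hat\kappa_+(k))^{-1/2}.$$
The logarithm of the right side is $O(\gamma^{-2}\log N)$, because $\sum_k|\hat\kappa(k)|\lesssim\gamma^{-2}$. ∎

**From now on we move the origin of microscopic time to $2N$**, and shift $\tau$ accordingly. Put $T_\gamma=T\wedge(\tau/N^3)$. The new initial law has entropy $O_\prec(\gamma^{-2})$. With probability tending to one,
$$\|X_\gamma(0)-X_0\|_{\mathcal C^{-3\alpha}}=o(1),\qquad\|X_\gamma(0)\|_\infty\lesssim\gamma^{-2\alpha},\qquad\sigma(s)\in\mathcal G\quad(s\le N^3T_\gamma).\tag{4.4}$$
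By Lemma 6(a) and the continuity of $X$, it suffices to prove the theorem for the shifted process.

## 5. Long-range exchanges

For any two distinct sites define
$$J_{yz}(\sigma)=(\sigma_y-\sigma_z)\frac{2\nu(\sigma^{yz})}{\nu(\sigma)+\nu(\sigma^{yz})}.$$
Then $|J_{yz}|\le4$, and $\nu(\sigma)J_{yz}(\sigma)$ changes sign under $\sigma\mapsto\sigma^{yz}$.

Put $d=\sigma_y-\sigma_z$, $\eta=h_y-h_z$ and $\kappa_0=\kappa(0)-\kappa(z-y)$. Then $H(\sigma^{yz})-H(\sigma)=d(\eta-d\kappa_0)$. Since $d\in\{0,\pm2\}$,
$$\begin{aligned}J_{yz}&=d-(1-\sigma_y\sigma_z)\tanh\big(\beta(\eta-d\kappa_0)\big)\\&=(1+2\beta\kappa_0)d-\beta(1-\sigma_y\sigma_z)\eta+O(|\eta|^3+|\kappa_0|^3).\end{aligned}\tag{5.1}$$

**Definition.** A function $V$ is *fast of strength at most $a$* if
$$V=\sum_{y,z}w(z-y)F_{yz}J_{yz},$$
where

- $w$ is a probability on $\{0<|r|\le R\}$, with $R\le\gamma^{-7/4}$;
- $F_{yz}(\sigma^{yz})=F_{yz}(\sigma)$;
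- $R^2\sum_{y,z}w(z-y)F_{yz}^2\le a^2$ on $\mathcal G'$.

**Lemma 8.** *Consider polynomially many deterministic families $(V_s)_{s\le s_1}$ of fast functions, with strengths at most $a_s$. The time $s_1$ may depend on the family. With probability tending to one, every family with $s_1\le N^3T_\gamma$ satisfies*
$$\Big|\int_0^{s_1}V_s(\sigma(s))\,ds\Big|\le\gamma^{-13/12}\Big(\int_0^{s_1}a_s^2\,ds\Big)^{1/2}.$$

*Proof.* Write $f^{yz}(\sigma)=f(\sigma^{yz})$, and let $\mathcal D(f)=\frac12\sum_b\nu(c_b(f^b-f)^2)$. We first show that
$$\sum_{y,z}w(z-y)\,\nu\big(1_{\mathcal G'}(f^{yz}-f)^2\big)\lesssim R^2\mathcal D(f).\tag{5.2}$$
Join $y$ to $z$ by a horizontal and then a vertical segment. Exchanging along this path and back realises $\sigma^{yz}$ in $O(R)$ steps, and uses each bond at most twice.

Each intermediate configuration $\sigma'$ is obtained from $\sigma$ by a fixed permutation of the path. This permutation moves all but two sites by at most one step. So $\delta=\sigma'-\sigma$ satisfies
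$$|\langle\delta,u\rangle|\lesssim R\|\nabla u\|_\infty+\|u\|_\infty\quad\text{for all }u.$$
In particular $\|\nabla\kappa*\delta\|_\infty\lesssim R\gamma^4+\gamma^3$. For $\sigma\in\mathcal G'$ it follows that
$$|H(\sigma')-H(\sigma)|\le|\langle\delta,h\rangle|+|\langle\delta,\kappa*\delta\rangle|\lesssim R\|\nabla h\|_\infty+R(R\gamma^4+\gamma^3)+1\lesssim1 .$$
Thus $\nu(\sigma)\lesssim\nu(\sigma')$. Cauchy–Schwarz along the path and summation over its translates prove (5.2).

Define $\tilde V$ by multiplying $F_{yz}$ by the indicator of $\{\sigma\in\mathcal G\text{ or }\sigma^{yz}\in\mathcal G\}$, and call the result $\tilde F_{yz}$. This coefficient is still invariant under the exchange, and it vanishes outside $\mathcal G'$. Also $\tilde V=V$ on $\mathcal G$.

By antisymmetry $\nu(\tilde F_{yz}J_{yz}ff^{yz})=0$. For $\nu(f^2)=1$, Cauchy–Schwarz and (5.2) give
$$|\nu(\tilde Vf^2)|=\Big|\sum_{y,z}w(z-y)\,\nu\big(\tilde F_{yz}J_{yz}f(f-f^{yz})\big)\Big|\lesssim a\,\mathcal D(f)^{1/2}.$$

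The Feynman–Kac bound [KL, App. 1, §7] states that
$$\log\mathbb E_\nu e^{\int U_s(\sigma(s))ds}\le\int\sup_{\nu(f^2)=1}\{\nu(U_sf^2)-\mathcal D(f)\}\,ds.$$
For $U=\vartheta\tilde V$ with $\vartheta\in\mathbb R$, the right side is at most $C\vartheta^2\int a_s^2ds$. By Chernoff's bound and a union bound, the event $\mathcal E$ that some truncated family violates the claimed estimate has $\mathbb P_\nu(\mathcal E)\le\exp(-c\gamma^{-13/6})$.

The entropy inequality [KL, App. 1, §8] and Lemma 7 now give
$$\mathbb P(\mathcal E)\le\frac{O_\prec(\gamma^{-2})+\log2}{\log(1/\mathbb P_\nu(\mathcal E))}\prec\gamma^{1/6}.$$
By (4.4), the truncation has no effect before time $N^3T_\gamma$. ∎

## 6. The current

The following deterministic statement is the core of the proof.

**Proposition 9.** *For every function $\phi$ on bonds there is a function $V$ such that, on $\mathcal G$,*
$$\langle\phi,j\rangle=\Big\langle\phi,\nabla\Big(\sigma-(\beta-\kappa(0))h+\tfrac13h^3\Big)\Big\rangle+V+O_\prec\big(\gamma^{31/6}|||\phi|||\big).$$
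*Here $V$ is a sum of boundedly many fast functions of strength $O_\prec(\gamma^{7/6}\|\phi\|_2)$.*

*Proof.* We treat one direction $e$ at a time and normalise $|||\phi|||=1$. Write $U\approx U'$ if $U-U'$ consists of fast functions and an error as in the statement. Throughout,
$$y=x+e,\qquad g_x=h_y-h_x,\qquad\zeta=\sigma-\beta h,\qquad\ell=\gamma^{-5/6}.$$
The permitted error is $\gamma^6\ell$, and the permitted strength is $\gamma^2\ell\|\phi\|_2$.

By rescaling and sampling a smooth radial bump, choose even probability kernels $\rho,\rho',\rho''$ supported respectively in
$$\ell\le|r|\le2\ell,\qquad3\ell\le|r|\le6\ell,\qquad\ell^2\le|r|\le2\ell^2 .$$

Put $[u]=\|u\|_1+\ell\|\nabla u\|_1$ and $|v|_*=\|v\|_\infty+\ell\|\nabla v\|_\infty$. Then $[\phi]\le1$ and $[uv]\lesssim[u]\,|v|_*$. By (4.1),
$$\langle\sigma,u\rangle\prec\ell^{-1}[u].\tag{6.1}$$
So averaging a spin against a weight that is smooth on scale $\ell$ gains a factor $\ell^{-1}$. In particular $|\rho*\sigma|_*$, $|\rho'*\sigma|_*$ and $|\rho*\zeta|_*$ are $O_\prec(\ell^{-1})$. Also $|h|_*\prec\gamma$ and $|g|_*\prec\gamma^2$.

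**Step 1: reduction to a quadratic term.** For the bond $b$ from $x$ to $y$, let $u=\beta(H(\sigma^b)-H(\sigma))$. Then
$$j_b=\tfrac12(\Phi(u)+\Phi(-u))J_{yx}.$$
The prefactor is invariant under the exchange and equals $1+O_\prec(\gamma^2)$. Hence $\langle\phi,j\rangle\approx\sum_x\phi_xJ_{yx}$.

For neighbours, $\kappa_0=O(\gamma^4)$. Also $|\langle\phi,\nabla\sigma\rangle|\le\|\nabla\phi\|_1\le\gamma^2$. So (5.1) gives
$$\langle\phi,j\rangle\approx\langle\phi,\nabla\zeta\rangle+\beta Q,\qquad Q=\sum_x\phi_xg_x\sigma_x\sigma_y .$$
Since $\beta-1\prec\gamma^2$, it remains to prove
$$Q\approx\big\langle\phi,\nabla(\tfrac13h^3+\kappa(0)h)\big\rangle.\tag{6.2}$$

**Step 2: exchanging $\sigma_y$ at distance $\ell$.** Write $\operatorname{Av}=\sum_z\rho(z-y)$, and use $d,\eta,\kappa_0$ as in (5.1). The exchange of $y$ and $z$ changes $g_x$ by $-d\kappa_1$, where
$$\kappa_1=\nabla_e\kappa(z-y)-\nabla_e\kappa(0).$$
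So $\sigma_x(g_x-\frac12d\kappa_1)$ is invariant under that exchange. It has size $O_\prec(\gamma^2)$, and therefore
$$\sum_x\phi_x\sigma_x\operatorname{Av}\big[(g_x-\tfrac12d\kappa_1)J_{yz}\big]\approx0.\tag{6.3}$$

For $|z-y|\lesssim\ell$ we have
$$\eta\prec\gamma^2\ell,\qquad|\kappa_0|\lesssim\gamma^4\ell^2,\qquad|\kappa_1|\lesssim\gamma^4\ell,\tag{6.4}$$
and each difference in $y$ or $z$ improves these bounds by $\ell^{-1}$. By (5.1),
$$\tfrac12dJ_{yz}=1-\sigma_y\sigma_z-\beta d\eta+O_\prec(\gamma^2).$$
Expand the bracket in (6.3) and collect the terms containing $\sigma_y$:
$$\begin{aligned}\operatorname{Av}\big[(g_x-\tfrac12d\kappa_1)J_{yz}\big]={}&g_x(\zeta-\rho*\zeta)_y+\sigma_yW_x-\bar\kappa_1\\&-\beta\operatorname{Av}\big[(2g_x\kappa_0+\kappa_1\eta)\sigma_z\big]+O_\prec(\gamma^6\ell),\end{aligned}$$
where $\bar\kappa_1=\operatorname{Av}\kappa_1$ and
$$W_x=\operatorname{Av}\big[(\beta g_x\eta+\kappa_1)\sigma_z+2\beta g_x\kappa_0+\beta\kappa_1\eta\big].\tag{6.5}$$
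By (6.1) and (6.4), the average on the second line of the expansion is $O_\prec(\gamma^6\ell)$, and $|W|_*\prec\gamma^4$.

Let $\Delta_e$ be the second difference in direction $e$. Since $\rho$ and $\kappa$ are even,
$$\bar\kappa_1=\tfrac12\sum_r\rho(r)\big(\Delta_e\kappa(r)-\Delta_e\kappa(0)\big)=O(\gamma^5\ell).\tag{6.6}$$
As $\langle\sigma,\phi\rangle\prec\gamma$, the contribution of $\bar\kappa_1$ to (6.3) is a permitted error. With $m=\beta h+\rho*\zeta$ we obtain
$$Q\approx\sum_x\phi_xg_x\sigma_xm_y-\sum_x\phi_xW_x\sigma_x\sigma_y .\tag{6.7}$$

**Step 3: the last sum in (6.7) is negligible.** Exchange $y$ with a site $z'$ distributed as $\rho'(z'-y)$. This leaves $\sigma_x$ and the spins $\sigma_z$ in (6.5) unchanged. It changes $\nabla h$ by $O(\gamma^4\ell)$, which is $\gamma^2\ell$ times the bound on $\nabla h$ used to estimate $W$. So the same estimate shows that $W_x$ changes by $O_\prec(\gamma^6\ell)$.

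Use the invariant coefficient $\frac12\phi_x\sigma_x(W_x(\sigma)+W_x(\sigma^{yz'}))$, together with $J_{yz'}=\sigma_y-\sigma_{z'}+O_\prec(\gamma^2\ell)$. This gives
$$\sum_x\phi_xW_x\sigma_x\sigma_y\approx\sum_x\sigma_x\phi_xW_x(\rho'*\sigma)_y\prec\gamma^4\ell^{-2}\le\gamma^6\ell,$$
where we used (6.1).

Now put $\sigma_x=\beta h_x+\zeta_x$ in the first sum of (6.7):
$$Q\approx\beta^2\sum_x\phi_xg_xh_xh_y+\sum_vF_v\zeta_v,\qquad F_v=\phi_vg_vm_{v+e}+\beta\sum_x\rho(v-y)\phi_xg_xh_x.\tag{6.8}$$
Since $3g_xh_xh_y=h_y^3-h_x^3-g_x^3$, the first term is $\langle\phi,\nabla h^3\rangle/3+O_\prec(\gamma^6)$. It remains to show that $\sum_vF_v\zeta_v\approx\kappa(0)\langle\phi,g\rangle$.

**Step 4: dependence of $F_v$ on $\sigma_v$.** We have $[F]\prec\gamma^2\ell^{-1}$ and $\|F\|_2\prec\gamma^2\ell^{-1}\|\phi\|_2$. The factor $\ell^{-1}$ will allow an exchange at distance $\ell^2$.

Write $F_v=F_v^\circ+\sigma_vF_v'$, where $F_v^\circ$ and $F_v'$ do not depend on $\sigma_v$. Regard (6.8) as defining a quadratic polynomial $F_v$ in real spin variables. Then $F'_v=G_v-\sigma_v\,\partial^2F_v/\partial\sigma_v^2$, where
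$$\begin{aligned}G_v=\frac{\partial F_v}{\partial\sigma_v}={}&\phi_v\big[\nabla_e\kappa(0)\,m_{v+e}+\beta(\kappa-\rho*\kappa)(e)\,g_v\big]\\&+\beta\sum_x\rho(v-y)\phi_x\big[\kappa(v-x)g_x-\nabla_e\kappa(v-y)h_x\big].\end{aligned}$$
This formula gives $[G]\prec\gamma^4$, $\|F'\|_2\prec\gamma^4\|\phi\|_2$ and $\sum_v|\partial^2F_v/\partial\sigma_v^2|\lesssim\gamma^6\ell$.

We have $\sigma_v\zeta_v=1-\beta\sigma_vh_v$, and $\langle\sigma,Gh\rangle\prec\gamma^5\ell^{-1}$ by (6.1). Therefore
$$\sum_v\sigma_vF'_v\zeta_v\approx\sum_vG_v=\beta\kappa(e)\langle\phi,g\rangle+\nabla_e\kappa(0)\big\langle\phi,\beta g+(\rho*\zeta)(\cdot+e)\big\rangle-\beta\bar\kappa_1\langle\phi,h\rangle.$$
The last term is a permitted error by (6.6).

For the middle term, let $f=(\rho*\phi)(\cdot-e)$. Since $\|f-\kappa*f\|_1\lesssim\gamma^{-1}\|\nabla\phi\|_1$, (4.1) gives
$$\langle\zeta,f\rangle=\langle\sigma,f-\kappa*f\rangle+(1-\beta)\langle h,f\rangle\prec\|\nabla\phi\|_1+\gamma^3\lesssim\gamma^2 .$$
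So the middle term is $O_\prec(\gamma^6)$. As $\beta\kappa(e)=\kappa(0)+O_\prec(\gamma^4)$, we conclude that
$$\sum_v\sigma_vF'_v\zeta_v\approx\kappa(0)\langle\phi,g\rangle.$$

**Step 5: exchanging $\sigma_v$ at distance $\ell^2$.** The function $F_v^\circ$ depends neither on $\sigma_v$ nor on spins farther than $C\gamma^{-1}$ from $v$. Since $\ell^2\gg\gamma^{-1}$, the sum $\sum_{v,z}\rho''(z-v)F_v^\circ J_{vz}$ is fast. Its strength is $O_\prec(\ell^2\cdot\gamma^2\ell^{-1}\|\phi\|_2)$, which is permitted.

At this distance $\kappa_0=\kappa(0)$, and $\rho''*\sigma\prec\gamma$. So (5.1) gives
$$\sum_z\rho''(z-v)J_{vz}=\zeta_v-(\rho''*\zeta)_v+\sigma_vW'_v+O_\prec(\gamma^3),$$
where
$$W'=2\beta\kappa(0)+\beta\big(h\,(\rho''*\sigma)-\rho''*(h\sigma)\big).$$
By (4.1) and (4.2), $|W'|_*\prec\gamma^2$. Hence
$$\sum_vF^\circ_v\sigma_vW'_v=\langle\sigma,FW'\rangle-\langle F',W'\rangle\prec\gamma^4\ell^{-2}+\gamma^6 .$$

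Finally, since $\kappa$ is even, $\|\nabla^n(\rho''-\kappa*\rho'')\|_1\lesssim(\gamma\ell^2)^{-2}\ell^{-2n}$. So (4.1) gives
$$\rho''*\zeta=(\rho''-\kappa*\rho'')*\sigma+(1-\beta)\rho''*h\prec\gamma(\gamma\ell^2)^{-2}=\gamma^{7/3}.$$
Multiplying by $\|F^\circ\|_1\prec\gamma^{17/6}$ gives $\gamma^{31/6}$. The $O_\prec(\gamma^3)$ remainder contributes less. Thus $\sum_vF_v^\circ\zeta_v\approx0$, and (6.2) follows. ∎

## 7. The noise

For a grid point $(t,x)$, write $\phi(s)=\phi^x_{N^3t-s}$. Integrals in $s$ below run over $[0,N^3t]$.

**Proposition 10.** *On an extension of the probability space there are independent standard Brownian motions $(W_b)$ with the following property. With probability tending to one, at all grid points with $t\le T_\gamma$,*
$$\int\langle\phi,dM\rangle-\sqrt2\int\langle\phi,dW\rangle\prec\gamma^{1+1/48}.$$

*Proof.* Partition $\Lambda$ into rectangles with sides between $L$ and $3L$, where $L=\gamma^{-2/3}$. A *cell* $C$ is the set of bonds of one direction that start in one rectangle. Let $\bar\phi$ be obtained by averaging $\phi$ over cells.

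By Poincaré's inequality and Lemma 2(ii), $\int\|\phi-\bar\phi\|_2^2ds\lesssim L^2\gamma^4$. By (2.3) and its Gaussian analogue, replacing $\phi$ by $\bar\phi$ in either integral costs $O_\prec(\gamma^{4/3})$.

**Step 1: the jump rates of a cell are nearly constant.** Let $q_b$ be the product of the two spins of $b$, and let $q_C$ be its mean over $C$. The martingale $\sum_{b\in C}M_b$ jumps by $\pm2$ at rates
$$r_C^\pm=\tfrac14\sum_{b\in C}c_b(1\pm\nabla_b\sigma-q_b),\qquad\text{so}\qquad\big|r_C^\pm-\tfrac14|C|\big|\lesssim|C|\,(L^{-1}+|q_C|).$$

For $b\in C$ starting at $v$, put $U_b=\sigma_{v+e}|C|^{-1}\sum_{b'\in C,\,v\notin b'}q_{b'}$. Then $|U_b|\le1$ and
$$|C|q_C^2=\sum_{b\in C}\sigma_vU_b+O(1).$$
Take $\rho$ and $\ell\gg L$ from Section 6. The function $U_b$ depends neither on $\sigma_v$ nor on $\sigma_z$ for $z-v\in\operatorname{supp}\rho$. On $\mathcal G$ we also have $\sum_z\rho(z-v)J_{vz}=\sigma_v+O_\prec(\ell^{-1})$.

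So $\sum_C|C|\bar\phi_C^2q_C^2$ is a sum of two fast functions and an error $O_\prec(\ell^{-1}\|\phi\|_2^2)$. The fast functions have strength
$$O(\ell\|\phi\|_\infty\|\phi\|_2)=O(\ell\gamma^3\|\phi\|_2).$$
Lemmas 8 and 2 give
$$\int\sum_C|C|\bar\phi_C^2q_C^2\,ds\prec\gamma^{-13/12}\ell\gamma^4+\ell^{-1}\gamma^2\lesssim\gamma^{2+1/12}.$$
By Cauchy–Schwarz, with probability tending to one and for all grid points with $t\le T_\gamma$,
$$\int\sum_{C,\pm}\bar\phi_C^2\,\big|r_C^\pm-\tfrac14|C|\big|\,ds\prec\gamma^{2+1/24}.\tag{7.1}$$

**Step 2: independent Poisson processes.** When $r_C^\pm>|C|/4$, discard each corresponding jump with probability $1-|C|/(4r_C^\pm)$. When $r_C^\pm<|C|/4$, add jumps at rate $|C|/4-r_C^\pm$.

The resulting counting processes have constant intensity $|C|/4$ and no common jumps. By Watanabe's characterisation they are independent Poisson processes. Let $\mathcal P_C^\pm$ denote their compensated versions. The martingale
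$$\int\langle\bar\phi,dM\rangle-2\sum_C\int\bar\phi_C\,d(\mathcal P_C^+-\mathcal P^-_C)$$
has jumps $O(\gamma^3)$, and its bracket is four times the left side of (7.1). By Freedman's inequality it is $O_\prec(\gamma^{1+1/48})$.

**Step 3: Brownian motions.** The Komlós–Major–Tusnády theorem [EK, Ch. 7, §5] couples a compensated unit-rate Poisson process with a Brownian motion. For $S\ge2$, their distance on $[0,S]$ exceeds $C\log S+u$ with probability at most $Ce^{-cu}$.

Apply this independently to each $\mathcal P_C^\pm$. We obtain independent standard Brownian motions $W_C$ such that, with probability tending to one,
$$\max_C\sup_{s\le N^3T}\big|2(\mathcal P_C^+-\mathcal P_C^-)-\sqrt{2|C|}\,W_C\big|\lesssim\log N.$$
Adding independent Gaussian components gives independent $W_b$ with $\sum_{b\in C}W_b=\sqrt{|C|}\,W_C$.

Integrate by parts in time. By Lemma 2(iii), this last replacement costs at most
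$$CL^{-2}\log N\Big(\sup_s\|\phi\|_1+\int\|\partial_s\phi\|_1ds\Big)\prec\gamma^{4/3}.\qquad∎$$

The $W_b$ need not be adapted to the particle system. This causes no difficulty, because the remaining comparison is pathwise.

## 8. Proof of Theorem 1

Define $A_\gamma$ by $\beta-\kappa(0)=1+\gamma^2(\mathfrak c'_\gamma+A_\gamma)$. Then $A_\gamma\to A$ by (1.1). Let
$$\mathcal F_\gamma(u)=\tfrac13u^3-(\mathfrak c'_\gamma+A_\gamma)u.$$
All statements below hold with probability tending to one.

**A closed equation.** At a grid point with $t\le T_\gamma$, test (2.2) against $\psi^x_{N^3t-s}$:
$$X_\gamma(t,x)=S^\gamma_tX_\gamma(0)(x)-\gamma^{-1}\!\int\langle\phi,j-\nabla(\sigma-h)\rangle\,ds-\gamma^{-1}\!\int\langle\phi,dM\rangle .$$

Proposition 9 replaces $j-\nabla(\sigma-h)$ by the lattice gradient of $\gamma^3\mathcal F_\gamma(X_\gamma)$. By Lemmas 8 and 2(ii), the fast terms contribute
$$O_\prec\big(\gamma^{-1}\cdot\gamma^{-13/12}\cdot\gamma^{7/6}\cdot\gamma\big)=O_\prec(\gamma^{1/12}).$$
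By Lemma 2(iii), the error term contributes
$$O_\prec\Big(\gamma^{-1}N^3\gamma^{31/6}N^{-1}\int_0^Tt^{-3/4}dt\Big)=O_\prec(\gamma^{1/6}).$$

After summation by parts, and up to $O(\gamma^\infty)$, the main term is the time integral of the multiplier $-1_{\mathcal B}\,\omega\hat K(\gamma k)e^{-(t-t')\lambda}$ applied to $\mathcal F_\gamma(X_\gamma(t'))$. Before $T_\gamma$ we have $\mathcal F_\gamma(X_\gamma)\prec1$. By Lemma 2(iv), replacing this multiplier by $\Delta S_{t-t'}$ costs $O_\prec(\gamma)$.

For the noise use Proposition 10. The discrete Fourier modes of $\operatorname{div}W$ are independent Brownian motions, up to conjugation. Normalising them defines the $w_k$ of Section 3 for $k\in\mathcal B\setminus0$ and positive times. Choose the remaining Brownian motions independently. Then
$$-\sqrt2\,\gamma^{-1}\int\langle\phi,dW\rangle=Z_\gamma(t,x)-S_t^\gamma Z_\gamma(0)(x)+O(\gamma^\infty).$$

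With $u_\gamma=X_\gamma(0)-Z_\gamma(0)$, we have shown that
$$X_\gamma(t)=Z_\gamma(t)+S_t^\gamma u_\gamma+\int_0^t\Delta S_{t-t'}\mathcal F_\gamma(X_\gamma)\,dt'+e_\gamma(t),\qquad\sup_{t\le T_\gamma}\|e_\gamma(t)\|_\infty\prec\gamma^{1/48}.\tag{8.1}$$
The bound extends from the grid to all $(t,x)$, including $t=T_\gamma$. Indeed, one jump changes $X_\gamma$ by $O(\gamma^2)$, and the other terms are $\frac14$-Hölder with constants at most $N^{20}$.

By (4.4) and Lemma 3, $\|u_\gamma\|_\infty\lesssim\gamma^{-2\alpha}$ and $u_\gamma\to X_0-Z(0)$ in $\mathcal C^{-3\alpha}$.

**Stability.** For $t\le T_\gamma$ set
$$Y_\gamma(t)=S_tu_\gamma+\int_0^t\Delta S_{t-t'}\mathcal F_\gamma(X_\gamma)\,dt'.$$
Then
$$X_\gamma-Z_\gamma-Y_\gamma=e_\gamma+(S_t^\gamma-S_t)u_\gamma.\tag{8.2}$$
By Lemma 2(i) and (iv), the right side is $O_\prec(\gamma^{1/48}+1_{t\le\gamma})$ uniformly in space. Put $f_\gamma=\mathcal F_\gamma(X_\gamma)-\mathcal F_\gamma(Y_\gamma+Z_\gamma)$ before $T_\gamma$, and $f_\gamma=0$ afterwards. Since $X_\gamma\prec1$ and $\mathfrak c'_\gamma\prec1$,
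$$\|f_\gamma\|_{L^8([0,T];L^\infty)}\prec\gamma^{1/48}.$$
This tends to zero by the choice of $\alpha_0$.

On $[0,T_\gamma]$, the function $Y_\gamma$ solves (3.1) with data
$$u_\gamma,\qquad A_\gamma,\qquad Z_\gamma,\qquad Z_\gamma^2-\mathfrak c'_\gamma,\qquad Z_\gamma^3-3\mathfrak c_\gamma'Z_\gamma+3f_\gamma .$$
By Lemma 3 these converge in probability to the data of $Y=X-Z$, with $a=3\alpha$. By Proposition 5 and Lemma 4,
$$\sup_{t\le T_\gamma}\|Y_\gamma(t)-Y(t)\|_{\mathcal C^{-3\alpha}}\to0\quad\text{in probability}.\tag{8.3}$$
Lemma 4 also shows that the supremum norm of the integral in (8.1) is bounded in probability.

**Removing the stopping time.** By (8.1), Lemma 2(i) and Lemma 3,
$$\sup_{t\le T_\gamma}\|X_\gamma(t)\|_\infty\lesssim\gamma^{-2\alpha}.$$
At time $\tau$ this norm exceeds $\gamma^{-3\alpha}$. Hence $T_\gamma=T$ with probability tending to one.

Finally, $(S_t^\gamma-S_t)u_\gamma$ is bounded in probability in $\mathcal C^{-3\alpha}$, uniformly in $t$. Each of its Fourier coefficients tends to zero uniformly in $t\le T$. So it tends to zero uniformly in $\mathcal C^{-4\alpha}$. Together with (8.2), (8.3) and Lemma 3, this proves the theorem. ∎

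## 9. Random initial data

Conditioning on $\sigma(0)$ and using Skorokhod's representation theorem gives the following.

**Corollary 11.** *Suppose that $X_\gamma(0)$ converges in law in $\mathcal C^{-\alpha}$, and that the second condition in (1.3) holds with probability tending to one. Then $X_\gamma$ converges in law in the Skorokhod space $D([0,T];\mathcal C^{-4\alpha})$. The limit is the solution of (1.2) with the limiting initial law and an independent noise.*

**Product measures.** Let $X_0\in\mathcal C^{-\alpha}$ and $K_\gamma=\gamma^{-2}K(\cdot/\gamma)$. Take independent spins with means $\gamma(K_\gamma*X_0)(x/N)=O(\gamma^{1-\alpha})$. Then $\mathbb EX_\gamma(0)\to X_0$ in $\mathcal C^{-\alpha}$.

By Hoeffding's inequality, with probability tending to one, the $n$-th Littlewood–Paley block of $X_\gamma(0)-\mathbb EX_\gamma(0)$ is $O(\min(1,\gamma2^n)\log N)$ for all $n$. Likewise $p_N*\sigma(0)$ is within $O(\gamma\log N)$ of its mean. So (1.3) holds in probability. The case $X_0=0$ is a quench from infinite temperature into the critical window.

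**Equilibrium.** For the kernels and side lengths considered in [HI], that paper shows that under $\nu$ the field converges in law to the $\Phi^4_2$ measure in $\mathcal C^{-a}$, for every $a>0$. Their normalisation differs from ours by a fixed rescaling, by the removal of the self-interaction, and by trigonometric interpolation. The last two change the field by $o(1)$ uniformly.

For the second condition in (1.3), apply Chatterjee's exchangeable-pair inequality [C, Thm. 1.5] to one heat-bath spin update. It shows that under $\nu$
$$\sum_xf_x\big(\sigma_x-\tanh\beta(h_x-\kappa(0)\sigma_x)\big)$$
is sub-Gaussian with variance parameter $O(\|f\|_2^2)$. Taking for $f$ the translates of $p_N$ gives
$$\|p_N*\sigma\|_\infty\lesssim\|h\|_\infty+\gamma\log N$$
with probability tending to one. By (2.1), used with $\alpha/2$, the right side is $o(\gamma^{1-2\alpha})$ in probability.

So, for smooth kernels in the setting of [HI], the stationary Kawasaki dynamics converges to the stationary solution of (1.2) whose marginal is the $\Phi^4_2$ measure.
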